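\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage[a4paper, total={6in, 9in}]{geometry}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sym}{Sym}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}

\title[Convexity estimates for inverse-concave speeds]{Convexity estimates for hypersurfaces moving by concave, strictly inverse-concave curvature functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that singularities of the $k$-harmonic mean curvature flow of compact immersed hypersurfaces in $\R^{n+1}$ are asymptotically convex for every $2\le k\le n-1$. The same holds along the whole of Lynch's interpolation between this flow and the mean curvature flow; for $k\geq 3$ the estimate was known only near the mean curvature end. These results follow from a convexity estimate for embedded or Alexandrov immersed solutions moving by any concave, strictly inverse-concave speed which vanishes on the boundary of its cone of definition. We also prove pointwise estimates for the derivatives of curvature, for which inverse-concavity is not needed.
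\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact manifold of dimension $n\ge 2$. This paper concerns the singularities of smooth families of immersions $F:M\times[0,T)\to\R^{n+1}$ which solve
\begin{equation}\label{eq:flow}
\partial_tF=-G\nu,\qquad G:=\gamma(\lambda).
\end{equation}
Here $\nu$ is a unit normal, $\lambda_1\le\dots\le\lambda_n$ are the principal curvatures, and $\gamma$ is a symmetric one-homogeneous function. When $\gamma$ is the trace, \eqref{eq:flow} is the mean curvature flow. Huisken--Sinestrari \cite{HS99a,HS99b} and White \cite{Whi03} showed that on a mean-convex solution of that flow, the negative part of the second fundamental form is negligible wherever the curvature is large. This convexity estimate underlies much of what is known about mean-convex singularities.

The $k$-harmonic mean curvature flow is a fully nonlinear alternative adapted to strictly $k$-convex hypersurfaces, meaning those with $\lambda_1+\dots+\lambda_k>0$. Its speed is the case $\rho=1$ of the family
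\[
\gamma_{k,\rho}(z):=\Bigg(\sum_{i_1<\dots<i_k}\frac{\rho}{z_{i_1}+\dots+z_{i_k}}+\frac{1-\rho}{z_1+\dots+z_n}\Bigg)^{-1},\qquad \rho\in(0,1],
\]
which Lynch introduced in \cite{Lyn22}. For $k=2$, Brendle--Huisken \cite{BH17} deduced a convexity estimate from a cylindrical estimate. For $3\le k\le n-1$, Lynch proved one under the assumption that $\rho$ is less than a small constant $\rho_0(n,k)$. We remove this assumption, and so reach the $k$-harmonic mean itself.

\begin{theorem}\label{thm:harmonic}
Let $2\le k\le n-1$ and $\rho\in(0,1]$. Let $F:M\times[0,T)\to\R^{n+1}$ be a compact, strictly $k$-convex, immersed solution of \eqref{eq:flow} with $\gamma=\gamma_{k,\rho}$. For every $\varepsilon>0$ there is a constant $C_\varepsilon=C_\varepsilon(n,k,\rho,M_0)$ such that
\[
\lambda_1\ge-\varepsilon G-C_\varepsilon\qquad\text{on }M\times[0,T).
\]
\end{theorem}

\subsection{General speeds}
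The proof uses little about $\gamma_{k,\rho}$. Let $\Gamma\subset\R^n$ be an open, symmetric, convex cone containing the positive cone. We call $\gamma:\Gamma\to(0,\infty)$ a \emph{concave admissible speed} if it is smooth, symmetric, one-homogeneous and concave, has positive partial derivatives, and extends continuously by zero to $\partial\Gamma$. We regard $\gamma$ also as a function on the set $\sym(\Gamma)$ of symmetric matrices with eigenvalues in $\Gamma$. For $Z$ positive-definite and $Y$ symmetric, set
\[
Q_Z(Y):=\ddot\gamma^{pq,rs}(Z)Y_{pq}Y_{rs}+2\dot\gamma^{pq}(Z)(YZ^{-1}Y)_{pq}.
\]
This is the second derivative of $P\mapsto\gamma(P^{-1})$ at $Z^{-1}$ in the direction $Z^{-1}YZ^{-1}$. The speed is \emph{inverse-concave} if $\gamma_*(P):=\gamma(P^{-1})^{-1}$ is concave, which by homogeneity is equivalent to $Q\ge0$. Andrews \cite{And07} showed that this condition preserves convexity. Without it convexity can be lost \cite{AMZ13}.

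\begin{definition}
The speed $\gamma$ is \emph{strictly inverse-concave} if for each compact set in $\sym(\Gamma)$ there is a $c>0$ such that $Q_Z(Y)\ge c|Y|^2$ for all positive-definite $Z$ in that set and all symmetric $Y$.
\end{definition}

The hypersurface $M_0$ is \emph{Alexandrov immersed} if $F(\cdot,0)$ extends to an immersion of a compact manifold $\Omega$ with $\partial\Omega=M$, with $\nu$ pointing out of $\Omega$. Connected embedded hypersurfaces of positive mean curvature have this property. So does every compact, strictly $(n-1)$-convex immersed hypersurface (Proposition \ref{prop:filling}).

\begin{theorem}\label{thm:main}
Let $\gamma$ be a concave admissible speed which is strictly inverse-concave. Let $F$ be a compact solution of \eqref{eq:flow} such that $M_0$ is Alexandrov immersed. For every $\varepsilon>0$ there is a constant $C_\varepsilon=C_\varepsilon(\gamma,M_0)$ such that
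\[
\lambda_1\ge-\varepsilon G-C_\varepsilon\qquad\text{on }M\times[0,T).
\]
\end{theorem}

Besides $\gamma_{k,\rho}$, the theorem applies to the roots $\sigma_k^{1/k}$ of the elementary symmetric polynomials on their G\aa rding cones. For $k\ge2$ these cones consist of strictly $(n-1)$-convex vectors, so all immersed solutions are covered. It also applies to $(\rho\gamma^{-1}+(1-\rho)\tr^{-1})^{-1}$ for every $\rho\in(0,1)$ and every inverse-concave $\gamma$ in our class. See Lemma \ref{lem:examples}.

Along the way we prove the following estimate, which needs only concavity.

\begin{theorem}\label{thm:derivative}
Let $\gamma$ be a concave admissible speed, and let $F$ be a compact solution of \eqref{eq:flow} such that $M_0$ is Alexandrov immersed. For each $m\ge1$ there is a constant $C_m=C_m(\gamma,M_0)$ such that $|\nabla^mA|\le C_mG^{m+1}$ on $M\times[0,T)$.
\end{theorem}

Convexity estimates were previously known for convex speeds \cite{ALM14}, for surfaces \cite{ALM15}, for concave speeds in the two-convex case \cite{BH17,LL20}, and for the speeds close to the trace considered in \cite{Lyn22}. Langford--McCoy \cite{LM25} localised these results. Sheng--Zhu \cite{SZ26} proved exterior noncollapsing under a shifted inverse-concavity condition, which they verified for an explicit small perturbation of the trace. The derivative estimates for nonlinear concave speeds in \cite{BH17,Lyn20} rely on a convexity estimate. Here the order is reversed.

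The difficulty with a concave speed is a gradient term of the wrong sign in the evolution of $\lambda_1$. Inverse-concavity controls this term only where the hypersurface is nearly convex, and so says nothing at a negative minimum of $\lambda_1/G$ of definite size. We therefore do not use the evolution of $\lambda_1$. We work instead with an approximate convex hull, whose motion is governed by its points of contact with the solution. At those points the solution is automatically nearly convex. This use of envelopes goes back to Alvarez--Lasry--Lions \cite{ALL97} and, for level sets, to Colesanti--Salani \cite{CS03}.

\subsection{Outline}
Section \ref{sec:prelim} contains notation and the algebraic lemmas. In Section \ref{sec:noncollapsing} we use the inscribed curvature to build a bounded subsolution $\phi$ whose equation controls $|\nabla A|^2$. In Section \ref{sec:derivative} we show that the solution spreads in every direction backwards in time. This keeps points of large curvature away from large inscribed balls, and yields Theorem \ref{thm:derivative}.

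We then rescale about points of high curvature, as in \cite{Whi03,HK17}. In Section \ref{sec:cylinder} the function $\phi$ takes the place of a monotonicity formula, and shows that the rescaled flows are cylindrical at large scales. In Section \ref{sec:envelope} we introduce an envelope $w$ of the arrival time $u$ and prove that it is a subsolution. The difference $w-u$ vanishes on the cylindrical region and grows at most quadratically. In Section \ref{sec:proof} we conclude that it vanishes in the limit, which gives the convexity estimate. Appendix \ref{app} shows that strictly $(n-1)$-convex immersions are Alexandrov immersed.

\begin{remark}
We do not treat speeds which are inverse-concave but not strictly so, such as $\sigma_k/\sigma_{k-1}$ with $k\geq2$. Nor do we treat curved ambient spaces, which are considered for small $\rho$ in \cite{Lyn22}. The constant $C_\varepsilon$ comes from a compactness argument and is not explicit.
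\end{remark}

\section{Notation and preliminary results}\label{sec:prelim}

Throughout, $\gamma$ is a concave admissible speed and $F$ is a maximal solution of \eqref{eq:flow} whose initial hypersurface is Alexandrov immersed. We write $M_t$ for the hypersurface at time $t$, $A$ for its second fundamental form, $H$ for its mean curvature, and
\[
r:=1/G
\]
for the curvature scale. Along the flow, $c$ and $C$ denote positive constants which depend only on $\gamma$ and $M_0$. They are unaffected by parabolic rescaling.

\subsection{Differentiating symmetric functions}
The function $\gamma$ is smooth and concave on the convex cone $\sym(\Gamma)$, and $\dot\gamma^{pq}$ is positive-definite there. If $Z$ is diagonal with distinct entries $z_p$, and $y_p:=Y_{pp}$, then by \cite{And07}
\[
\ddot\gamma(Z)[Y,Y]=\sum_{p,q}\ddot\gamma^{pq}y_py_q+2\sum_{p<q}\frac{\dot\gamma^p-\dot\gamma^q}{z_p-z_q}Y_{pq}^2 .
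\]
Concavity and symmetry give $\gamma(Z)\le\gamma(I)\tr (Z)/n$, so $H>0$. We extend $\gamma$ by zero to all symmetric matrices. The extension is continuous and nondecreasing. For $a,b>0$ the set $\{\gamma\ge a,\ |Z|\le b\}$ is a compact convex subset of $\sym(\Gamma)$.

\subsection{Evolution equations}
Set $\cL:=\partial_t-\dot\gamma^{pq}\nabla_p\nabla_q$, $\langle X,Y\rangle_\gamma:=\dot\gamma^{pq}X_pY_q$ and $|A|_\gamma^2:=\dot\gamma^{pq}A^2_{pq}$. Then $\partial_t\nu=\nabla G$, and (see \cite{And94})
\begin{equation}\label{eq:evol}
\begin{gathered}
\cL F=0,\qquad \cL\nu=|A|^2_\gamma\nu,\qquad \cL G=|A|_\gamma^2G,\\
\cL A^i_j=|A|_\gamma^2A^i_j+\ddot\gamma[\nabla^iA,\nabla_jA].
\end{gathered}
\end{equation}
In particular $\min_{M_t}G$ is nondecreasing. An \emph{upper support} for a continuous function at a point is a smooth function which lies above it on a backward parabolic neighbourhood and agrees with it at the point. A differential inequality holds \emph{in the viscosity sense} if every upper support satisfies it at the point of contact.

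\subsection{The enclosed region}
We give $\Omega$ the flat metric induced by its immersion. Any metric ball in $\Omega$ which does not meet $\partial\Omega$ is mapped isometrically onto a Euclidean ball, and we identify the two. For a compact flat manifold with boundary, let $\tau(y)$ be the distance from a boundary point $y$ to its cut point. If $\tau(y)$ is less than the focal distance at $y$, then some other boundary point $y'$ has the same cut point.

\begin{lemma}\label{lem:double}
Suppose the boundary has positive mean curvature. Let $y\ne y'$ have the same cut point, and suppose it is focal for neither. Then $\tau$ does not have a local minimum at $y$.
\end{lemma}

\begin{proof}
Suppose it does. Let $d_1,d_2$ be the smooth distance functions to the pieces of boundary near $y,y'$, defined near the cut point. Points of $\{d_1=\tau(y)\}$ lie at distance exactly $\tau(y)$ from the boundary, so $d_2\ge\tau(y)$ on this hypersurface, with equality at the cut point. There we get $\nabla d_2=-\nabla d_1$, and then $\Delta(d_1+d_2)\ge0$. But positive mean curvature implies $\Delta d_i<0$.
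\end{proof}

Hence a boundary of positive mean curvature has a collar of width $1/\max\lambda_n$. On a compact time interval we can therefore lift the flow to $\Omega$ in steps of uniform length. It follows that each $M_t$ is embedded in $\Omega$ and bounds a compact region $\Omega_t$, and that these regions are strictly decreasing. For the mean curvature flow this was observed in \cite{LMB}.

\subsection{Algebraic properties of the speeds}

\begin{lemma}\label{lem:examples}
The following speeds are strictly inverse-concave:
\begin{enumerate}[(i)]
\item $\gamma_{k,1}$, for $2\le k\le n-1$;
\item $\sigma_k^{1/k}$, for $1\le k\le n$;
\item $\gamma_\rho:=(\rho\gamma^{-1}+(1-\rho)\tr^{-1})^{-1}$, for $0<\rho<1$ and any concave admissible speed $\gamma$ which is inverse-concave.
\end{enumerate}
In particular, $\gamma_{k,\rho}$ is strictly inverse-concave for $2\le k\le n-1$ and all $\rho\in(0,1]$.
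\end{lemma}

\begin{proof}
Let $Z>0$ range over a compact subset of $\sym(\Gamma)$, on which the constants in this proof depend. We may take $Z$ diagonal with distinct entries. Then
\[
Q_Z(Y)=\sum_{p,q}\ddot\gamma^{pq}y_py_q+2\sum_p\frac{\dot\gamma^p}{z_p}y_p^2+2\sum_{p<q}\Big(\frac{\dot\gamma^p-\dot\gamma^q}{z_p-z_q}+\frac{\dot\gamma^p}{z_q}+\frac{\dot\gamma^q}{z_p}\Big)Y_{pq}^2 .
\]

(i) For a $k$-element set $I$ write $z_I:=\sum_{i\in I}z_i$, so that $\dot\gamma^p=\gamma^2\sum_{I\ni p}z_I^{-2}$. By Lagrange's identity the first two sums add up to
\[
\frac{2(\dot\gamma^py_p)^2}{\gamma}+2\gamma^2\sum_I\frac1{z_I^{3}}\sum_{i<j\in I}\frac{(z_jy_i-z_iy_j)^2}{z_iz_j}\ge c\big((\dot\gamma^py_p)^2+|z\wedge y|^2\big).
\]
This is at least $c|y|^2$, because $\dot\gamma^pz_p=\gamma$. In the coefficient of $Y_{pq}^2$, pair the sets $J\cup\{p\}$ and $J\cup\{q\}$, where $p,q\notin J$. Their sums satisfy $a\ge z_p$ and $b\ge z_q$, and they contribute a positive multiple of
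\[
-\frac1{a^2b}-\frac1{ab^2}+\frac1{a^2z_q}+\frac1{b^2z_p}\ge0 .
\]
A set containing both $p$ and $q$ contributes $2\gamma^2z_I^{-2}(z_p^{-1}+z_q^{-1})\ge c$.

(ii) By H\"older's inequality the symmetric function $x\mapsto\gamma(e^{x_1},\dots,e^{x_n})$ is convex. Hence the matrix $\ddot\gamma^{pq}+\dot\gamma^pz_p^{-1}\delta_{pq}$ is nonnegative, and $(z_p\dot\gamma^p-z_q\dot\gamma^q)(z_p-z_q)\ge0$. This gives
\[
Q_Z(Y)\ge\sum_p\frac{\dot\gamma^p}{z_p}y_p^2+2\sum_{p<q}\frac{\dot\gamma^q}{z_p}Y_{pq}^2\ge c|Y|^2 .
\]

(iii) Let primes denote derivatives along $Z^{-1}+sZ^{-1}YZ^{-1}$. The form $Q$ of the speed $\gamma_\rho$ is
\[
-\gamma_\rho^2\big(\rho\gamma_*''+(1-\rho)\tr_*''\big)+2\gamma_\rho^{-1}(\dot\gamma^{pq}_\rho Y_{pq})^2 .
\]
Here $\gamma_*''\le0$. With $Y_0:=Y-(\tr Y/\tr Z)Z$ we have
\[
-\tr_*''=2(\tr Z)^{-2}\tr(Y_0Z^{-1}Y_0)\ge c|Y_0|^2 .
\]
Finally, $|Y_0|^2+(\dot\gamma^{pq}_\rho Y_{pq})^2\ge c|Y|^2$.
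\end{proof}

The next lemma is the only place where inverse-concavity is used. The supporting inequality in its proof is of the type considered in \cite{AL16} and, with a negative shift, in \cite{SZ26}.

\begin{lemma}\label{lem:shift}
Suppose $\gamma$ is strictly inverse-concave and let $C_0>0$. There is a $\beta_0\in(0,1)$ with the following property. Let $0<\beta\le\beta_0$, let $a_i>0$ be finitely many weights with sum one, and let $B_i\in\sym(\Gamma)$ satisfy
\[
|B_i|\le C_0\gamma(B_i),\qquad S_i:=B_i+\beta I>0,\qquad\sum_i a_i\gamma(B_i)\le1 .
\]
Then $\bar S:=(\sum_i a_iS_i^{-1})^{-1}$ satisfies $\gamma(\bar S-\beta I)\le1$.
\end{lemma}

\begin{proof}
Constants in this proof depend on $\gamma$ and $C_0$. Put $\bar B:=\bar S-\beta I$ and suppose $\gamma(\bar B)>1$. Since $0<\bar S\le\sum a_iS_i\le(C_0+1)I$, the matrix $\bar B$ lies in a fixed compact subset of $\sym(\Gamma)$, and $|\bar S|\ge c$. Let $g(P):=\gamma(P^{-1}-\beta I)$. The affine function tangent to $g$ at $\bar S^{-1}$ is
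\[
l(P)=\gamma(\bar B)+\dot\gamma^{pq}(\bar B)(\bar S-\bar SP\bar S)_{pq}.
\]
It suffices to prove $l(S_i^{-1})\le\gamma(B_i)$ for each $i$, since averaging then gives $\gamma(\bar B)\le1$. We have
\[
l(S_i^{-1})\le C-\frac{c}{C_0\gamma(B_i)+\beta}.
\]
So there are constants $\epsilon\in(0,1)$ and $C_1$ such that, provided $\beta\le\epsilon$, the desired inequality holds whenever $\gamma(B_i)\le\epsilon$ or $\gamma(B_i)\ge C_1$.

In the remaining case, $S_i^{-1}$ and $\bar S^{-1}$ lie in a fixed convex set $\mathcal C=\{P\ge C_2^{-1}I\}$. Suppose $P\in\mathcal C$ and $g(P)>\epsilon/2$. The segment from $B:=P^{-1}-\beta I$ to $S:=P^{-1}$ then lies in a fixed compact subset of $\sym(\Gamma)$. The second derivative of $g$ at $P$ in the direction $PYP$ is
\[
\ddot\gamma(B)[Y,Y]+2\dot\gamma^{pq}(B)(YS^{-1}Y)_{pq}\ge(1-C\beta)Q_S(Y)-C\beta|Y|^2,
\]
which is nonnegative if $\beta$ is small. Therefore $\max\{g,\epsilon\}$ is locally convex on $\mathcal C$, and hence convex. It agrees with $g$ near $\bar S^{-1}$, so it lies above $l$. Thus $l(S_i^{-1})\le g(S_i^{-1})=\gamma(B_i)$.
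\end{proof}

\section{Uniform parabolicity and noncollapsing}\label{sec:noncollapsing}

\begin{lemma}\label{lem:pinching}
There is a constant $C_0$ such that $A/G$ lies in the compact set $\cK:=\{\gamma=1,\ |Z|\le C_0\}$ on $M\times[0,T)$. The function $h:=(H+|A|)/G$ is bounded and satisfies
\[
\cL h\le C|\nabla\log G|^2-c\frac{|\nabla A|^2}{G^2}.
\]
\end{lemma}

\begin{proof}
Let $E_p:=\nabla_pA-(\nabla_p\log|A|)A$. The matrix $\ddot\gamma[\nabla_iA,\nabla_jA]$ is nonpositive and $I+A/|A|$ is nonnegative, so \eqref{eq:evol} gives
\[
\cL h\le2\langle\nabla\log G,\nabla h\rangle_\gamma-\frac{\dot\gamma^{pq}\langle E_p,E_q\rangle}{G|A|}.
\]
By the maximum principle $h$ is bounded. Since $H>0$, this proves the first claim. It follows that
\[
cI\le\dot\gamma\le CI,\qquad cG^2\le|A|^2_\gamma\le CG^2 .
\]
Next, $\nabla_pG=\dot\gamma^{ij}(E_p)_{ij}+G\nabla_p\log|A|$, so $|\nabla A|\le C(|E|+|\nabla G|)$. Also $|\nabla h|\le C|\nabla A|/G$. The second claim now follows from Young's inequality.
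\end{proof}

Let $\mu(x,t)^{-1}$ be the radius of the largest ball in $\Omega_t$ which touches $M_t$ at $x$. This radius is the cut distance, so $\mu$ is continuous, and $\mu\ge\lambda_n\geq cG$. The next lemma is the noncollapsing inequality of Andrews--Langford--McCoy \cite{ALM13}, with the gradient term exploited in \cite{Bre15,LL20}. We include a proof, since we need it in $\Omega$ and also at points where $\mu=\lambda_n$.

\begin{lemma}\label{lem:inscribed}
In the viscosity sense, $\cL\mu\le|A|_\gamma^2\mu-c|\nabla\mu|^2/\mu$.
\end{lemma}

\begin{proof}
Let $\varphi$ be an upper support for $\mu$ at $(x,t)$, and let $e_i$ be a principal frame there. Because $H>0$, we have $0\le\varphi-\lambda_i\le n\varphi$ at this point. Consider
\[
Z(x',y',t'):=\tfrac12\varphi(x',t')|V|^2+\langle V,\nu(x',t')\rangle,\qquad V:=F(y',t')-F(x',t').
\]

Suppose first that $\varphi>\lambda_n$ at $(x,t)$. Then the inscribed ball touches $M_t$ at a second point $y$. The function $Z$ vanishes at $(x,y,t)$, and is nonnegative at nearby points with $t'\le t$. Write $d:=|V|$ and $V_i:=\langle V,e_i\rangle$. At the point of contact $\nu(y)=\nu+\varphi V$, which is the reflection of $\nu$ in $V^\perp$. So the vectors $e_i+\delta_i$, where $\delta_i:=-2V_iV/d^2$, form an orthonormal basis at $y$.

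Take normal coordinates at $x$ and $y$ adapted to these bases, and put $\mathcal D:=\partial_t-\sum_i\dot\gamma^i(\partial_{x^i}+\partial_{y^i})^2$, with $\dot\gamma^i$ evaluated at $x$. By concavity $\mathcal DV=b\,\nu(y)$ with $b=\sum_i\dot\gamma^iA_{ii}(y)-G(y)\ge0$. The condition $\partial_{x^i}Z=0$ reads $\nabla_i\varphi=2(\varphi-\lambda_i)V_i/d^2$. Using \eqref{eq:evol} and $\langle V,\nu\rangle=-\varphi d^2/2$, we obtain
\begin{align*}
0\ge\mathcal DZ&=\frac{d^2}2(\cL\varphi-|A|^2_\gamma\varphi)+b-\sum_i\dot\gamma^i\big(2\nabla_i\varphi\langle V,\delta_i\rangle+\varphi|\delta_i|^2+2\lambda_i\langle\delta_i,e_i\rangle\big)\\
&=\frac{d^2}2(\cL\varphi-|A|^2_\gamma\varphi)+b+d^2\sum_i\dot\gamma^i\frac{(\nabla_i\varphi)^2}{\varphi-\lambda_i}.
\end{align*}
This proves the claim in the first case.

Now suppose $\varphi=\lambda_n$ at $(x,t)$. Along the geodesic $y(s)$ from $x$ in the direction $e_n$ we have $0\le Z(x,y(s),t)=-\frac16s^3\nabla_nA_{nn}+O(s^4)$, so $\nabla_nA_{nn}=0$. For any local extension $X$ of $e_n$, the function $\langle(\varphi-A)X,X\rangle$ is nonnegative and vanishes at $(x,t)$. Hence $\nabla_i\varphi=\nabla_iA_{nn}$, and $W:=\nabla\varphi/(n\varphi)$ is orthogonal to $e_n$. Choose $X$ with $\nabla_nX=W$ and $\nabla_pX=0$ for $p<n$. Applying $\cL$, and using concavity and the Codazzi equations, we find
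\[
0\ge\cL\varphi-|A|_\gamma^2\varphi+\dot\gamma^n\big(4\langle W,\nabla\varphi\rangle-2\langle(\varphi-A)W,W\rangle\big).
\]
The last term is at least $2\dot\gamma^n|\nabla\varphi|^2/(n\varphi)$.
\end{proof}

\begin{proposition}\label{prop:phi}
We have $\mu\le CG$. Moreover, there is a continuous, scale-invariant function $\phi$ on $M\times[0,T)$ such that $0\le\phi\le C$ and, in the viscosity sense,
\begin{equation}\label{eq:phi}
\cL\phi\le-\frac{|\nabla A|^2}{G^2}.
\end{equation}
\end{proposition}

\begin{proof}
In the viscosity sense, $m:=\mu/G$ satisfies
\[
\cL m\le2\langle\nabla\log G,\nabla m\rangle_\gamma-cm|\nabla\log m+\nabla\log G|^2 .
\]
By the maximum principle $m\le C$. Since also $m\ge c$, Young's inequality gives $\cL m\le C|\nabla m|^2-c|\nabla\log G|^2$. Hence $\cL e^{bm}\le-c|\nabla\log G|^2$ for a large constant $b$. By Lemma \ref{lem:pinching} we may take $\phi=b_1h+b_2e^{bm}$, choosing first $b_1$ and then $b_2$ large.
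\end{proof}

\section{Derivative estimates}\label{sec:derivative}

We first show that, backwards in time, the solution spreads a definite distance in every direction.

\begin{lemma}\label{lem:spread}
There are constants $0<\epsilon<\Lambda$ with the following property. Let $q\in M_t$ and $s\ge r(q)$. Suppose that $t\ge s^2$ and that $\bar B_{\Lambda s}(q)$ does not meet $\partial\Omega$. Then for each unit vector $e$ there are a time $t'\in[t-s^2,t]$ and a point $x\in M_{t'}\cap\bar B_{\Lambda s}(q)$ such that $\langle x-q,e\rangle<-\epsilon s$.
\end{lemma}

\begin{proof}
Rescale so that $s=1$, and let $\tau\in[0,1]$ be the time elapsed since $t-1$. If the claim fails, then $z:=\langle x-q,e\rangle+\epsilon$ takes values in $[0,2\Lambda]$ on the part of the flow in $\bar B_\Lambda(q)$. Let $\omega:=|\nabla z|$, so that $\omega^2=1-\langle\nu,e\rangle^2$. By \eqref{eq:evol},
\[
\cL\big(z(2\Lambda-z)\big)\ge c\omega^2,\qquad \cL\omega^2\le-cG^2+CG^2\omega^2,\qquad|\nabla\omega^2|\le CG\omega .
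\]
The function $\chi:=(1+G)^{-2}$ satisfies $\cL\chi\le0$ and $|\nabla\chi|\le2\chi|\nabla\log G|$. Since $\chi G^2=(1+r)^{-2}$, there is a $c_0>0$ such that
\[
\cL(\chi\omega^2)\le-\frac{c_0}{(1+r)^2}+C\omega^2+C\omega|\nabla\log G| .
\]
We also have $\cL\log(1+r^2)\ge-C-C|\nabla\log G|^2$ and $\cL|x-q|^2\ge-C$. So for suitable constants $b$ and $C_1$, the function
\[
f:=\log(1+r^2)+b(\sup\phi-\phi)+|x-q|^2
\]
satisfies $f(q)\le C_1$ and $\cL f\ge|\nabla\log G|^2-C_1$. Here and below, $\phi$ is replaced by an upper support when it is differentiated.

Choose $\delta>0$ so small that $c_0(1+r)^{-2}+\delta\log(1+r^2)\ge12C_1\delta$ for all $r>0$. This is possible because the second term suffices once $\log(1+r^2)\geq 12C_1$. Define
\[
\Psi:=Nz(2\Lambda-z)-\tau\chi\omega^2+\delta(1+\tau)f+3C_1\delta\tau-6C_1\delta\tau^2 .
\]
If $N$ is large in terms of $\delta$, Young's inequality gives
\[
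\cL\Psi\ge C_1\delta+\tau\Big(\frac{c_0}{(1+r)^2}+\delta\log(1+r^2)-12C_1\delta\Big)>0 .
\]
We have $\Psi\ge0$ when $\tau=0$. Choose $\Lambda$ with $\delta\Lambda^2\ge1+6C_1\delta$, so that $\Psi\ge0$ on $\partial B_\Lambda(q)$ as well. By the maximum principle $\Psi\ge0$ throughout. But $\Psi(q)\le2N\Lambda\epsilon-C_1\delta$, which is negative if $\epsilon$ is small.
\end{proof}

Fix times $0<t_0<t_1<T$.

\begin{proposition}\label{prop:ball}
Let $q\in M_t$ with $t\ge t_0$, and let $B\subset\Omega_t$ be an open ball of radius $R$. Then
\[
R\le C\big(r(q)+\dist(q,B)\big).
\]
In particular, if $p\in M_{t'}$ with $t'\ge t$, then $r(p)\le C(r(q)+\dist(p,q))$.
\end{proposition}

\begin{proof}
Put $s:=r(q)+2\dist(q,B)/\epsilon$. Since $R\le C$, we may assume $s$ is so small that Lemma \ref{lem:spread} applies. Let $p_0\in\partial B$ be nearest to $q$, and let $e$ be the outward normal to $B$ at $p_0$. The lemma provides a point $x$ on $M_t$ or an earlier hypersurface such that $|x-p_0|\le2\Lambda s$ and $\langle x-p_0,e\rangle\le-\epsilon s/2$. This point is not in $B$, so
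\[
0\le|x-p_0|^2+2R\langle x-p_0,e\rangle\le4\Lambda^2s^2-\epsilon Rs .
\]
For the second claim take $B$ to be the inscribed ball at $p$. It lies in $\Omega_t$, and its radius is at least $c\,r(p)$ by Proposition \ref{prop:phi}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:derivative}]
It suffices to consider $p\in M_t$ with $t\ge t_1$. Rescale so that $G(p)=1$. By Proposition \ref{prop:ball}, $G$ and $|A|$ are bounded by $C$ in $B_c(p)$ during the times $[t-c^2,t]$. On a smaller backward parabolic neighbourhood of $p$, the solution is therefore the graph of a function $f$ with bounded Hessian and bounded time derivative. By interpolation $Df$ is H\"older continuous. With a suitable orientation, the equation for $f$ is
\[
\partial_tf=\gamma(\Pi\, D^2f\,\Pi),\qquad\Pi:=(I+Df\otimes Df)^{-1/2}.
\]
On the cone over $\cK$, the speed agrees with the concave, uniformly elliptic function $Z\mapsto\min_{Y\in\cK}\dot\gamma^{pq}(Y)Z_{pq}$. The interior $C^{2,\alpha}$ estimate for concave, uniformly parabolic equations with H\"older dependence on $(x,t)$ \cite{Kry82,Wan92} thus applies. It gives $G\ge1/2$ on a neighbourhood of definite size. There the equation is smooth with uniform bounds, and Schauder estimates bound all higher derivatives.
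\end{proof}

\subsection{The arrival time}
The \emph{arrival time} $u$ is the smooth function on $\bigcup_tM_t\subset\Omega$ which equals $t$ on $M_t$. Its gradient is $-r\nu$. We regard $r$, $\phi$ and the other geometric quantities as functions on the same set.

Take a time $t<T$ and a closed Euclidean ball in $\Omega_{t_1}$. On this ball consider the function which equals $u-t$ outside $\Omega_t$ and $0$ on $\Omega_t$. We call any function $v$ obtained from it by a translation and a parabolic rescaling a \emph{truncated arrival time}. We write $U$ for the part of its domain which is not interior to the rescaled $\Omega_t$. Thus $v\le0$, and on $U$ the function $v$ is smooth with $|Dv|=r>0$.

\begin{lemma}\label{lem:arrival}
Every truncated arrival time $v$ has the following properties.
\begin{enumerate}[(a)]
\item On $U$ we have $-D^2v|_{Dv^\perp}=A/G\in\cK$ and $|D^mv|\le C_mr^{2-m}$ for $m\ge2$.
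\item $r(x)\le C(r(y)+|x-y|)$ for all $x,y\in U$.
\item If $x\in U$ and $\bar B_s(x)$ lies in the domain, then $\min_{\bar B_s(x)}v\le v(x)-cs^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), differentiate $Dv=-r\nu$, noting that the derivative in the direction $\nu$ is $-r\partial_t$. Then use Theorem \ref{thm:derivative} and \eqref{eq:evol}.

If $v(y)\le v(x)$, then (b) is Proposition \ref{prop:ball}. Otherwise, let $x'$ be the first point on the segment from $x$ to $y$ at which $v=v(y)$. By (a), $r(x)\le r(x')+C|x-x'|$, and the first case applies to $x'$ and $y$.

For (c), note that $\cL v=1$, so $\cL(Cv+|\cdot-x|^2)>0$ for large $C$. The minimum of this function over $U\cap\bar B_s(x)$ is therefore attained on $\partial B_s(x)$.
\end{proof}

\section{Cylindrical structure at large scales}\label{sec:cylinder}

Let $p_j\in M_{\tau_j}$ be points with $r_j:=r(p_j)\to0$. Then $\tau_j\to T$. Let $u_j$ be the arrival time truncated at $\tau_j$, translated so that $p_j$ is the origin, and rescaled so that $r(0)=1$. For large $j$ it is defined on $\bar B_{R_j}$, where $R_j:=r_j^{-1/2}\to\infty$. By Lemma \ref{lem:arrival}(b),
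\begin{equation}\label{eq:growth}
|Du_j|\le C(1+|x|),\qquad|u_j|\le C(1+|x|)^2 .
\end{equation}
We show that $u_j$ is close to the arrival time of a shrinking cylinder at every large scale. Cylinders are detected by applying the strong maximum principle to $\phi$, much as is done with $H/G$ for convex ancient solutions in \cite{Lyn21}.

\begin{lemma}\label{lem:rigidity}
Let $v_m$ be truncated arrival times on balls exhausting $\R^{n+1}$, with $0\in U_m$, $v_m(0)=0$ and $r(0)\le1$. Write $\phi_m$ for the corresponding functions $\phi$. Suppose there are a number $\theta$ and points $o_m\in U_m$ such that $o_m\to0$, $\phi_m(o_m)\to\theta$, and
\[
\limsup_{m\to\infty}\sup_{B_R\cap U_m}\phi_m\le\theta\qquad\text{for every }R .
\]
Then a subsequence converges locally uniformly to a function $v$ with the following structure. There are an affine subspace $\Pi$ of codimension at least two, and numbers $\kappa,\varrho,-t_*\in[c,C]$, such that on $\{\dist(\cdot,\Pi)\ge\varrho\}$ the convergence is smooth and $v$ equals
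\[
v_{\rm cyl}:=t_*+\frac\kappa2\big(\varrho^2-\dist(\cdot,\Pi)^2\big).
\]
On $\{\dist(\cdot,\Pi)\le\varrho\}$ we have $-C\le v\le0$.
\end{lemma}

\begin{proof}
The bounds \eqref{eq:growth} hold for $v_m$, so a subsequence converges locally uniformly to some $v\le0$. By Lemma \ref{lem:arrival}(a) the convergence is $C^1$ on $\{v<0\}$ and smooth on the open set $\mathcal R:=\{v<0,\ Dv\ne0\}$. The level sets of $v$ in $\mathcal R$ solve \eqref{eq:flow}. The upper limit
\[
\bar\phi(x):=\limsup_{m\to\infty,\ y\to x}\phi_m(y)
\]
is at most $\theta$, and is an upper semicontinuous viscosity solution of the inequality \eqref{eq:phi} on $\mathcal R$ (see \cite[Section 6]{CIL92}).

We first find a point of $\mathcal R$ where $\bar\phi=\theta$. Choose positive $\eta_m\to0$ such that $\sup_{\bar B_1\cap U_m}\phi_m-\phi_m(o_m)=o(\eta_m)$. By \eqref{eq:evol} we have $\cL r\le-c/r$, so
\[
\cL\big(r\sqrt{\eta_m-v_m}\big)\le-\frac{c\sqrt{\eta_m-v_m}}r-\frac r{2\sqrt{\eta_m-v_m}}\le-c .
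\]
Thus $W_m:=Nr\sqrt{\eta_m-v_m}-|x|^2$ satisfies $\cL W_m<0$ for a large constant $N$. By \eqref{eq:phi}, the maximum of $\phi_m+\eta_mW_m$ over $\bar B_1\cap U_m$ is attained at some $x_m\in\partial B_1$. Comparing with $o_m$ gives $\phi_m(x_m)\to\theta$ and $W_m(x_m)\ge-o(1)$. Since $r$ and $|v_m|$ are at most $C$ on $\bar B_1$, both are at least $c$ at $x_m$ for large $m$. A limit point $x_*$ of the $x_m$ therefore lies in $\mathcal Z:=\mathcal R\cap\{\bar\phi=\theta\}$, and $r(x_*)$ and $-t_*:=-v(x_*)$ lie in $[c,C]$.

The set $\mathcal Z$ is closed in $\mathcal R$. By the strong maximum principle for viscosity subsolutions \cite{DaL04}, it contains a backward parabolic neighbourhood of each of its points. By \eqref{eq:phi}, $\nabla A=0$ on such a neighbourhood.

Let $\Sigma$ be the component of $\mathcal R\cap\{v=t_*\}$ through $x_*$. Then $\Sigma\subset\mathcal Z$, so $|Dv|$ is constant on $\Sigma$. It follows that $\Sigma$ is closed in $\R^{n+1}$. A complete connected hypersurface with parallel, nonzero second fundamental form is a round sphere or cylinder \cite{Law69}, so $\Sigma=\{\dist(\cdot,\Pi)=\varrho\}$. The nonzero eigenvalue $\kappa$ of $A/G\in\cK$ lies in $[c,C]$, and $r(x_*)=\kappa\varrho$.

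Follow the flow backwards from a point of $\Sigma$. As long as the trajectory stays in $\mathcal R$ it stays in $\mathcal Z$, where $\partial_t\nu=0$ and $\partial_tA=|A|^2_\gamma A$. So it coincides with the corresponding trajectory of the shrinking cylinder. Along that trajectory $r$ increases backwards in time, so it never leaves $\mathcal R$. These trajectories fill the exterior of $\Sigma$, and hence $v=v_{\rm cyl}$ there. Inside $\Sigma$, Lemma \ref{lem:arrival}(b) with $y\in\Sigma$ shows that $v$ is $C$-Lipschitz, so $v\ge-C$.
\end{proof}

Pass to a subsequence along which $\theta(R):=\lim_j\sup_{B_R\cap U_j}\phi$ exists for every positive integer $R$. The numbers $\theta(R)$ are bounded and nondecreasing. Let $\theta$ be their limit.

\begin{proposition}\label{prop:cyl}
There is a constant $C_*$ such that for all $\beta,\delta>0$ there is an $L\ge1$ with the following property. For each $R$, and all $j$ sufficiently large depending on $R$, every point $x\in B_R$ with $u_j(x)\le-\delta^2(L+|x|)^2$ satisfies $|Du_j(x)|^2\le C_*|u_j(x)|$ and
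\begin{equation}\label{eq:parab}
u_j(y)\le u_j(x)+\langle Du_j(x),y-x\rangle+\frac\beta2|y-x|^2\qquad\text{for all }y\in\bar B_{R_j}.
\end{equation}
\end{proposition}

\begin{proof}
Let $v$ be as in Lemma \ref{lem:rigidity}, and suppose $v(\bar x)=-C_1$, where $C_1$ is a large constant. Then $\bar x$ lies outside the solid cylinder, at a distance $d$ from it with $\kappa d^2/2\ge\sup(v-v_{\rm cyl})$. Expanding the quadratic polynomial $v_{\rm cyl}$ about $\bar x$ gives
\begin{equation}\label{eq:tangent}
v(y)\le v(\bar x)+\langle Dv(\bar x),y-\bar x\rangle\qquad\text{for all }y\in\R^{n+1}.
\end{equation}
Also $|Dv(\bar x)|^2<C_*|v(\bar x)|$ for a suitable constant $C_*$. Fix these values of $C_1$ and $C_*$.

Suppose the proposition fails for some $\beta$ and $\delta$. Then for each integer $m$ there is an $R(m)$ such that, for arbitrarily large $j$, the conclusion fails at some $x\in B_{R(m)}$ with $u_j(x)\le-\delta^2(m^2+|x|)^2$. Choose such a $j=j(m)$ so large that:
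\begin{itemize}
\item the ball of radius $m(1+R(m))$ lies in $B_{R_j}$, and $\phi\le\theta+1/m$ on its intersection with $U_j$;
\item $\phi\ge\theta(m)-1/m$ at some point of $B_m\cap U_j$.
\end{itemize}
Define $s_m>0$ by $u_j(x)=-C_1s_m^2$. By \eqref{eq:growth},
\[
c\delta(m^2+|x|)\le s_m\le C(1+R(m)).
\]
So the functions $v_m:=s_m^{-2}u_{j(m)}(s_m\,\cdot)$ satisfy the hypotheses of Lemma \ref{lem:rigidity}. Along a subsequence $v_m\to v$ and $x/s_m\to\bar x$, with $v(\bar x)=-C_1$.

Both conclusions are scale-invariant, and we claim they hold for $v_m$ at $x/s_m$ when $m$ is large. The gradient bound follows from smooth convergence near $\bar x$. Inequality \eqref{eq:parab} holds for $y$ in a fixed small ball about $\bar x$, since $D^2v\le0$ there. It holds outside a fixed large ball, since $v_m\le0$. In between, it follows from \eqref{eq:tangent} and uniform convergence. This is a contradiction.
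\end{proof}

\section{An envelope of the arrival time}\label{sec:envelope}

From now on $\gamma$ is strictly inverse-concave. Let $\beta_0$ be given by Lemma \ref{lem:shift}, with $C_0$ as in Lemma \ref{lem:pinching}, and fix $0<\beta<\beta_0$. For a truncated arrival time $v$ on a closed ball $\mathcal B$, define
\[
w(x):=\sup\Big\{\min_iv(y_i)-\frac\beta2\sum_ia_i|y_i-x|^2\Big\}.
\]
The supremum is over all finite convex combinations $x=\sum a_iy_i$ with $y_i\in\mathcal B$ and $a_i>0$. By Carath\'eodory's theorem $n+3$ points suffice, so the supremum is attained and $w$ is upper semicontinuous. We have $v\le w\le0$, and the construction commutes with translations and parabolic rescalings. Averaging \eqref{eq:parab} over the points $y_i$ shows that
\begin{equation}\label{eq:contact}
w(x)=v(x)\quad\text{at every point $x$ where $v$ satisfies \eqref{eq:parab}.}
\end{equation}

When $\beta=0$, the superlevel sets of $w$ are the convex hulls of those of $v$. The penalty localises the construction. The price is a shift of size $\beta$ in the curvatures, which Lemma \ref{lem:shift} absorbs.

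\begin{proposition}\label{prop:envelope}
Suppose $\psi$ is smooth, $w-\psi$ has a local maximum at $x$, and $p:=D\psi(x)\ne0$. Suppose the closed ball about $x$ of radius $2|p|/\beta+(2|w(x)|/\beta)^{1/2}$ lies in the interior of $\mathcal B$. Then
\[
\gamma\big(-D^2\psi(x)|_{p^\perp}\big)\le1 .
\]
\end{proposition}

\begin{proof}
We may assume $\psi(x)=w(x)$. Let $y_i,a_i$ attain the supremum at $x$, and let $t:=\min_i v(y_i)\le0$. We use $M_t$ and $\Omega_t$ for the rescaled flow. Put
\[
z:=x-\frac p\beta,\qquad\chi:=\psi-\frac\beta2|\cdot-z|^2,\qquad R^2:=\sum_ia_i|y_i-z|^2 .
\]
Then $D\chi(x)=0$. For any convex combination $x'=\sum a_i'y_i'$ near $x$ with $v(y_i')\ge t'$ we have
\begin{equation}\label{eq:variation}
t'-\frac\beta2\sum_ia_i'|y_i'-z|^2\le\chi(x'),
\end{equation}
and equality holds for the original configuration. Since $R^2=|x-z|^2+\sum a_i|y_i-x|^2$, we have $R>0$, and by hypothesis $\bar B_R(z)$ lies in the interior of $\mathcal B$.

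\emph{Step 1: first variations.} Add a point $y$ with $v(y)\ge t$ to the configuration, with a small weight. The first-order term in \eqref{eq:variation} gives $|y-z|\ge R$. Hence the open ball $B_R(z)$ is disjoint from $\Omega_t$, and each $y_i$ lies on its boundary. So $y_i\in M_t$, and the normal there is $\nu_i=(z-y_i)/R$. If $A_i$ and $G_i$ are the second fundamental form and speed at $y_i$, then
\[
B_i:=\beta RA_i\qquad\text{satisfies}\qquad S_i:=B_i+\beta I\ge0 .
\]
Next move each $y_i$ backwards along the flow for a time $s$, with initial velocity $G_i\nu_i$, and take $t'=t-s$. This gives
\begin{equation}\label{eq:speeds}
\sum_ia_i\gamma(B_i)=\beta R\sum_ia_iG_i\le1 .
\end{equation}

\emph{Step 2: second variations.} Move $y_i$ along a geodesic of $M_t$ with velocity $X_i\in\nu_i^\perp$, and replace $a_i$ by $a_i+sb_i$, where $\sum b_i=0$. Then
\[
|y_i(s)-z|^2=R^2+s^2\big(|X_i|^2+RA_i(X_i,X_i)\big)+O(s^3).
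\]
The barycentre moves with velocity $\xi=\sum a_iX_i+\sum b_iy_i$. The second sum is an arbitrary element of the space $E$ spanned by the differences $\nu_i-\nu_l$. So \eqref{eq:variation} gives
\begin{equation}\label{eq:second}
\beta|\xi|^2-D^2\psi(\xi,\xi)\le\sum_ia_iS_i(X_i,X_i)\qquad\text{whenever }\xi-\sum_ia_iX_i\in E .
\end{equation}

\emph{Step 3: comparing tangent spaces.} The vector $\bar\nu:=\sum a_i\nu_i=(z-x)/R$ is a nonzero multiple of $p$. We construct linear maps $T_i:p^\perp\to\nu_i^\perp$ with $|T_i\xi|\le|\xi|$ and $T_i\xi-\xi\in E$. If $E=0$ we take the identity.

Otherwise, let $\nu_i^E$ be the orthogonal projection of $\nu_i$ to $E$, and similarly for other vectors. The vector $\nu_i-\nu_i^E$ does not depend on $i$. So all the $\nu_i^E$ have the same nonzero length, and $|\bar\nu^E|\le|\nu_i^E|$. Set
\[
T_i\xi:=\xi-\xi^E+\frac{\langle\xi^E,\bar\nu^E\rangle}{|\nu_i^E|^2}\,\nu_i^E .
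\]
Then $\langle T_i\xi,\nu_i\rangle=\langle\xi,\bar\nu\rangle=0$, and the last term has length at most $|\xi^E|$, as required.

The ordered eigenvalues of $T_i^*S_iT_i$ are those of $S_i^{1/2}T_iT_i^*S_i^{1/2}\le S_i$. So there is a form $\tilde S_i\ge T_i^*S_iT_i$ on $p^\perp$ with the same eigenvalues as $S_i$. Put $B:=-D^2\psi(x)|_{p^\perp}$. Taking $X_i=T_i\xi_i$ in \eqref{eq:second} gives
\[
(B+\beta I)(\xi,\xi)\le\sum_ia_i\tilde S_i(\xi_i,\xi_i)\qquad\text{whenever }\xi_i\in p^\perp\text{ and }\xi=\sum_ia_i\xi_i .
\]

\emph{Step 4: conclusion.} Since $|\xi|^2\le\sum a_i|\xi_i|^2$, the last inequality survives adding $(\beta_0-\beta)I$ to $B+\beta I$ and to each $\tilde S_i$. The resulting forms $\hat S_i$ are positive-definite, and $\hat S_i-\beta_0I$ has the same eigenvalues as $B_i$. Let $\bar S:=(\sum a_i\hat S_i^{-1})^{-1}$ and choose $\xi_i=\hat S_i^{-1}\bar S\xi$. We obtain $B+\beta_0I\le\bar S$. By \eqref{eq:speeds}, Lemma \ref{lem:shift} and the monotonicity of $\gamma$,
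\[
\gamma(B)\le\gamma(\bar S-\beta_0I)\le1 .\qedhere
\]
\end{proof}

\section{Proof of the convexity estimate}\label{sec:proof}

Let $u_j$ be the sequence from Section \ref{sec:cylinder}, and let $w_j$ be its envelopes. To compare the two we must localise. The resulting error term is unbounded where the curvature is large. We absorb it by first taking the infimum of $u_j$ over small balls, a device familiar from Caffarelli's work on free boundaries \cite{Caf87}.

\begin{proposition}\label{prop:liouville}
We have $\sup_{B_1}(w_j-u_j)\to0$ as $j\to\infty$.
\end{proposition}

\begin{proof}
Suppose instead that $\sup_{B_1}(w_j-u_j)\ge\eta>0$ along a subsequence. We will choose a large constant $N$ and then a small constant $\delta$, both depending only on $\gamma$ and $M_0$. The constants $c$ and $C$ below are independent of these choices. Let $L$ be given by Proposition \ref{prop:cyl}.

\emph{Step 1: normalisation.} Let $x_j$ maximise $(w_j-u_j)/(L+|x|)^3$ over $\bar B_{R_j}$, and put $s_j:=L+|x_j|$. The maximum is at least $\eta/(L+1)^3$, and by \eqref{eq:growth} it is at most $C/s_j$. So $s_j$ is bounded. Fix a large $j$, move $x_j$ to the origin and rescale by $s_j^{-1}$. Call the resulting functions $v$ and $w$. They are defined on a ball which is as large as we please. With $d:=(w-v)(0)>0$ we have
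\[
w-v\le8d\qquad\text{on }\bar B_1 .
\]
By Proposition \ref{prop:cyl} and \eqref{eq:contact},
\begin{equation}\label{eq:good}
w=v\quad\text{and}\quad r^2\le C_*|v|\qquad\text{on }B_2\cap\{v\le-9\delta^2\}.
\end{equation}
In particular $v(0)>-9\delta^2$, and so $d<9\delta^2$.

By Lemma \ref{lem:arrival}(c), each point of $U\cap B_{3/2}$ with $v\ge-16\delta^2$ lies within distance $C\delta$ of a point where $v=-16\delta^2$. So \eqref{eq:good} and Lemma \ref{lem:arrival}(b) give
\begin{equation}\label{eq:lip}
|Dv|\le C\delta\qquad\text{on }U\cap B_{3/2}\cap\{v\ge-16\delta^2\}.
\end{equation}

\emph{Step 2: an interior maximum.} Set $\ell:=Nd$ and $f(x):=v(x)+8d|x|^2$. We maximise $w(y)-f(x)$ over the compact set
\[
|y|\le1,\qquad v(y)\ge-9\delta^2,\qquad|x-y|\le\ell .
\]
The maximum is at least $d$. If $\delta$ is small in terms of $N$, then \eqref{eq:lip} holds on $U\cap\bar B_\ell(y)$, and $|f(x)-f(y)|\le C\delta\ell\le d/2$. Hence
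\[
w(y)-f(x)\le(w-v)(y)-8d|y|^2+d/2 .
\]
The right-hand side is at most $d/2$ if $|y|=1$ or $v(y)=-9\delta^2$. So at a maximum point $(x,y)$, which we now fix, the first two constraints are strict. Since $w\le0$ we have $v(x)<0$, and $f$ is smooth near $x$.

\emph{Step 3: a lower bound for the gradient.} The point $x$ minimises $f$ over $\bar B_\ell(y)$. So on this ball
\[
v\ge t:=v(x)-C\ell^2/N .
\]
By Lemma \ref{lem:arrival}(c) there is a point $q$ with $v(q)=t$ and $|q-x|\le C\ell/\sqrt N$. Proposition \ref{prop:ball} and Lemma \ref{lem:arrival}(b) give
\[
\ell\le C\big(r(q)+|q-x|\big)\le Cr(x)+C\ell/\sqrt N .
\]
Moreover $|Df-Dv|\le Cd=C\ell/N$ at $x$. So for large $N$,
\[
\sigma:=|Df(x)|\ge c\ell .
\]
In particular $|x-y|=\ell$ and $Df(x)=\sigma\omega$, where $\omega:=(y-x)/\ell$.

The unit vectors $\omega$ and $Dv(x)/|Dv(x)|$ differ by at most $Cd/\sigma$. By \eqref{eq:lip} we may assume $\sigma\le1$. Lemma \ref{lem:arrival}(a) now shows that, in a suitable orthonormal basis,
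\begin{equation}\label{eq:tilt}
\big|-D^2f(x)|_{\omega^\perp}-Z\big|\le Cd/\sigma\qquad\text{for some }Z\in\cK .
\end{equation}

\emph{Step 4: a test function.} Put $\kappa:=N^{-1/2}\ell/\sigma$, so that
\[
0<\kappa\le CN^{-1/2},\qquad \frac d\sigma=\frac{\sigma\kappa^2}\ell=N^{-1/2}\kappa .
\]
Let $o:=y+(\ell/\kappa)\omega$. For $y'$ near $y$, define
\[
X(y'):=y'-\ell\frac{o-y'}{|o-y'|},\qquad\psi:=f\circ X .
\]
Then $X(y)=x$ and $|X(y')-y'|=\ell$, so $w-\psi$ has a local maximum at $y$. We have $X(y+s\omega)=x+s\omega$, and for a unit vector $\xi\perp\omega$,
\[
X(y+s\xi)=x+s(1+\kappa)\xi+\frac{s^2\kappa^2}{2\ell}\omega+O(s^3).
\]
Hence $D\psi(y)=\sigma\omega$, and by \eqref{eq:tilt},
\[
-D^2\psi(y)|_{\omega^\perp}=-(1+\kappa)^2D^2f(x)|_{\omega^\perp}-\frac{\sigma\kappa^2}\ell I=(1+\kappa)^2(Z+\mathcal E),
\]
where $|\mathcal E|\le CN^{-1/2}\kappa$. The speed is Lipschitz near $\cK$ and equals one on $\cK$. So for large $N$,
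\[
\gamma\big(-D^2\psi(y)|_{\omega^\perp}\big)\ge(1+\kappa)^2\big(1-CN^{-1/2}\kappa\big)>1 .
\]
Since $\sigma\le1$ and $|w(y)|\le9\delta^2$, the hypothesis of Proposition \ref{prop:envelope} on the size of the domain holds for large $j$. We have reached a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose the estimate fails for some $\varepsilon>0$. Since $|A|\le CG$, there are points $p_j$ with $G(p_j)\to\infty$ and $\lambda_1(p_j)\le-\varepsilon G(p_j)$. Form the functions $u_j$ as in Section \ref{sec:cylinder}, and their envelopes $w_j$ with $\beta<\min\{\beta_0,\varepsilon/2\}$.

In the rescaled flow $G=1$ and $-C\le\lambda_1\le-\varepsilon$ at the origin. Let $y(s)$ be a unit-speed geodesic of the final hypersurface which passes through the origin in the direction of the smallest principal curvature. By Theorem \ref{thm:derivative} and Lemma \ref{lem:arrival}(b),
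\[
x_s:=\frac{y(s)+y(-s)}2=-\frac{\lambda_1}2s^2\nu+O(s^3),
\]
uniformly in $j$. We have $Du_j(0)=-\nu$ and $|D^2u_j|\le C$ on $U_j$. So for small $s$ the segment from $0$ to $x_s$ lies in $U_j$, and
\[
u_j(x_s)\le-\frac\varepsilon2s^2+Cs^3 .
\]
On the other hand, $u_j(y(\pm s))=0$ and $|y(\pm s)-x_s|\le s$, so $w_j(x_s)\ge-\beta s^2/2$. Therefore
\[
(w_j-u_j)(x_s)\ge\frac\varepsilon4s^2-Cs^3 .
\]
For a fixed small $s$ the right-hand side is positive and independent of $j$. This contradicts Proposition \ref{prop:liouville}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:harmonic}]
The function $\gamma_{k,\rho}$ is a concave admissible speed on the $k$-positive cone, and it is strictly inverse-concave by Lemma \ref{lem:examples}. Since $k\le n-1$, the initial hypersurface is strictly $(n-1)$-convex, so it is Alexandrov immersed by Proposition \ref{prop:filling}. Theorem \ref{thm:main} applies.
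\end{proof}

\appendix

\section{Alexandrov immersions}\label{app}

The idea of filling an immersed hypersurface one hyperplane slice at a time is taken from Gromov \cite{Gro91}. We give the argument in the form we need.

\begin{proposition}\label{prop:filling}
Let $F:M\to\R^{n+1}$ be an immersion of a compact manifold, with unit normal $\nu$, such that $\lambda_1+\dots+\lambda_{n-1}>0$. Then $F$ is Alexandrov immersed.
\end{proposition}

\begin{proof}
Move $F$ slightly in the direction $-\nu$ to a self-transverse immersion. It suffices to fill the new hypersurface, since the collar between the two can be attached afterwards. The multiple points now have measure zero in $M$. By Sard's theorem there is a unit vector $e$ such that $z:=\langle F,e\rangle$ is a Morse function and none of its critical points is a multiple point.

For a regular value $s$, the slice $\Sigma_s:=z^{-1}(s)$ is immersed in $e^\perp$. It has positive mean curvature, because the trace of $A$ on every $(n-1)$-plane is positive. We construct the part of $\Omega$ below height $s$ for increasing $s$, starting from the empty set. Its top face is a compact manifold $D_s$, immersed in $e^\perp$, with boundary $\Sigma_s$.

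It is enough to show that for each $s_0$ there is an $\epsilon>0$ such that a filling up to a height $s\in(s_0-\epsilon,s_0)$ extends to the height $s_0+\epsilon$. Indeed, we can then pass the maximum of $z$. Beyond it $D_s$ is a closed $n$-manifold immersed in $\R^n$, and so is empty.

Consider a critical point at height $s_0$. Near its image, $F(M)$ consists of a single graph over a closed ball $V\subset e^\perp$ in Morse coordinates $(a,b)\in\R^i\times\R^{n-i}$. Here $i$ is the number of positive principal curvatures, so $i\ge2$. We take these balls to be disjoint. The slice at height $s$ of the inner side of the graph is
\[
V_s=V\cap\{|a|^2\le|b|^2+s_0-s\}\qquad\text{or}\qquad V_s=V\cap\{|b|^2\ge|a|^2+s_0-s\},
\]
according as $\nu=e$ or $\nu=-e$ at the critical point.

Let $s$ be slightly less than $s_0$. In the first case $V_s$ is star-shaped, and the part of $\Sigma_s$ over $V$ is diffeomorphic to $S^{i-1}\times\bar B^{n-i}$, which is connected. In the second case $V_s$ deformation retracts onto the part of $\Sigma_s$ over $V$. The part of $D_s$ over $V_s$ is a covering space of $V_s$. So in both cases the inclusion of $\Sigma_s$ in $D_s$ extends to a section over $V_s$. Thus the part of $D_s$ over $V$ is the disjoint union of one copy of $V_s$ and some copies of $V$.

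Let $V'\subset V$ be the concentric ball of half the radius, and let $\Sigma_s'$ be the part of $\Sigma_s$ which does not lie over the interior of any $V'$. There is a $\delta>0$, independent of $s$ near $s_0$, with two properties. First, the focal distance on $\Sigma_s'$ exceeds $\delta$. Second, by the description just given, the cut distance $\tau$ is at least $\delta$ at points of $\Sigma_s$ within $2\delta$ of any $\partial V'$.

We claim that $\tau\ge\delta$ on all of $\Sigma_s'$. Otherwise its minimum over $\Sigma_s'$ is attained at a point $y$ further than $2\delta$ from every $V'$. A second point $y'$ with the same cut point then also lies in $\Sigma'_s$, contrary to Lemma \ref{lem:double}.

For small $\epsilon$, and away from the balls $V'$, the slices $\Sigma_{s'}$ with $|s'-s_0|\le\epsilon$ are normal graphs over $\Sigma_s$ of height less than $\delta/2$. There we obtain $D_{s'}$ from $D_s$ by attaching an outer collar and moving the boundary within the resulting two-sided collar. Over each $V$ we replace the copy of $V_s$ by $V_{s'}$ and keep the copies of $V$. The two constructions agree on their overlap, and the union of the $D_{s'}$ is the required extension.
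\end{proof}

\end{document}
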